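# Global well-posedness of the energy-critical NLS on the product of a circle with an arbitrary closed surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing quintic Schrödinger equation is globally well-posed for arbitrary $H^1$ data on $\mathbb T\times\Sigma$, where $\Sigma$ is any smooth closed Riemannian surface. The main new linear ingredient is the lossless $L^6$ Strichartz estimate on the circle on the optimal time scale $1/\log N$.

## 1. Introduction

On a closed Riemannian three-manifold $X$, consider
$$i\partial_tu+\Delta u=F(u):=|u|^4u,\qquad u(0)=u_0.\tag{1}$$
Smooth solutions conserve the mass $\|u\|_2^2$ and the quantity $\mathcal E(u)=\frac12\|u\|_{H^1}^2+\frac16\|u\|_6^6$.

### Previous results

Herr, Tataru and Tzvetkov [HTT] proved global well-posedness for small $H^1$ data on $\mathbb T^3$. Later work extended this as follows.

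- **Tori.** Ionescu and Pausader [IP] removed the smallness assumption. See [KV, St] for rectangular tori, [K] for higher dimensions, and [CW] for the focusing equation below the ground state.
- **Curved manifolds, small data.** Herr [H] treated Zoll manifolds, and Herr and Strunk [HS] treated $\mathbb S^1\times\mathbb S^2$. See [Z] for local theory on products of spheres and tori.
- **Curved manifolds, large data.** Pausader, Tzvetkov and Wang [PTW] treated the round sphere $\mathbb S^3$.

All these results rely on an explicit or tightly clustered spectrum. On a general closed three-manifold, global well-posedness in $H^1$ is known for the subcritical cubic equation [BGT].

### New results

Let $X=\mathbb T_z\times\Sigma_y$ carry the product metric. The circle may have any length; by scaling we take it to be $2\pi$. Fix an even $\varphi\in C_c^\infty(-1,1)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-\frac12,\frac12]$. For dyadic $K\geq1$, put
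$$P_{\le K}=\varphi(D_z/K)\,\varphi(\sqrt{-\Delta_\Sigma}/K),$$
and let $P_1=P_{\le1}$ and $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$. Write $Z(I)=L^6(I\times\mathbb T;L^\infty(\Sigma))$.

**Theorem 1.** *Let $\Sigma$ be any smooth closed Riemannian surface. For every $u_0\in H^1(X)$, equation (1) has a solution $u\in C(\mathbb R;H^1)$ with the following properties.*

*(a) For each compact interval $I$ there is $A$ such that*
$$\|P_{\le N}u\|_{Z(J)}^6\le A(1+|J|\log N)\tag{2}$$
*for all intervals $J\subset I$ and all dyadic $N\ge2$. The solution is unique among solutions in $C_tL^2\cap L^\infty_{t,\rm loc}H^1$ with this property.*

*(b) Mass and energy are conserved. For every $T$, the map $u_0\mapsto u$ is continuous from $H^1$ to $C([-T,T];H^1)$.*

*(c) If $u_0\in H^s$ with $s\ge1$, then $u\in C(\mathbb R;H^s)$.*

*The same conclusions hold for the focusing equation if $\|u_0\|_{H^1}$ is small.*

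The manifold of [HTT, IP] is the case where $\Sigma$ is a flat square torus. Theorem 1 assumes nothing about the curvature, spectrum or geodesic flow of $\Sigma$. To my knowledge, for general $\Sigma$ (a hyperbolic surface, for example) it is new even for small smooth data. For $\mathbb S^1\times\mathbb S^2$, the large data statement is new.

I do not claim Lipschitz dependence in $H^1$ for general $\Sigma$, although it is known on $\mathbb T^3$. Arbitrary closed three-manifolds are not covered.

**Theorem 2.** *If at most $N$ of the coefficients $c_n$ are nonzero, then for every interval $I$,*
$$\int_I\int_{\mathbb T}\Big|\sum_nc_ne^{i(nz-n^2t)}\Big|^6dz\,dt\lesssim(1+|I|\log 2N)\Big(\sum_n|c_n|^2\Big)^3.$$

The case $|I|\approx1$ is due to Deng, Fan, Guo, Guo and Luo [DFGGL], who report an independent proof by Li and Yung. Skouloudis and Yu [SY] proved a lossless estimate on intervals of length $(\log N)^{-C}$ for a large $C$. The case $|I|=1/\log N$ is left open in [DFGGL]. It is optimal by Bourgain's lower bound [B93], and our proof of Theorem 1 needs this power of the logarithm.

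### Sources of ideas

Combining square-function level sets with local bilinear restriction comes from the high–low method [GMW]. A 3-adic counterpart of our reduction to a bilinear estimate appears in [DFGGL]. The new device is a partition of the frequencies into intervals of roughly equal mass, which replaces wave-packet pruning.

Iteration on logarithmic time intervals follows Herr and Kwak [HK]. The uniqueness proof is of Yudovich type, as in [BGT]. Section 5 uses induction on energy [B99], with Euclidean profiles and their extinction as in [IP].

### Quoted results

We use the Strichartz theorem [KT], the Christ–Kiselev lemma [CK], and the following results.

**(Q1)** [BGT, §2] The kernel of $\varphi(\sqrt{-\Delta_\Sigma}/K)$ is $O_m(K^2(1+Kd(y,y'))^{-m})$ for every $m$. The kernel of $e^{it\Delta_\Sigma}\varphi(\sqrt{-\Delta_\Sigma}/K)$ is $O(|t|^{-1})$ for $|t|\le c/K$.

**(Q2)** [B93, Lemma 3.18] Let $k_M(t,z)=\sum_n\varphi(n/M)e^{i(nz-n^2t)}$. If $(j,q)=1$, $1\le q\le M$ and $\beta:=|t/2\pi-j/q|\le1/(qM)$, then
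$$|k_M(t,z)|\lesssim Mq^{-1/2}(1+M^2\beta)^{-1/2}.$$

**(Q3)** [CKSTT] For every $\phi\in\dot H^1(\mathbb R^3)$, equation (1) on $\mathbb R^3$ has a global solution $U\in C(\mathbb R;\dot H^1)$ with $U(0)=\phi$ and $\nabla U\in L^\infty_tL^2_x\cap L^2_tL^6_x$.

Constants may depend on $\Sigma$. Time intervals on $\mathbb T$ and $X$ have length at most $1$, which suffices by subdivision. We write $\operatorname{avg}_Q$ for the average over $Q$.

## 2. The circle

### Local mass

Functions in this subsection take values in a Hilbert space. A *$K$-wave* is a function $\sum_{|n|\le K}c_ne^{i(nz-n^2t)}$, with $K$ dyadic. For $0<r\le1$ let
$$p_r(z)=\sum_ke^{-r|k|}e^{ikz}\approx\frac r{r^2+|z|^2},\qquad m_rf=p_r*|f|^2.$$
Convolution is in $z$, with respect to normalized measure. Note that $p_1<2.2$ and $p_{r'}\lesssim\max(r/r',r'/r)\,p_r$. We need four elementary facts.

**(P1)** If the spectrum of $f$ lies in an interval of length $O(1/r)$, then $|f|^2\lesssim m_rf$. If $f$ is a $K$-wave and $r\ge1/K$, then $m_r(\partial_zf)\lesssim K^2m_rf$.

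Both follow from a smooth reproducing kernel and Cauchy–Schwarz. For the second, also use $p_r*p_{1/K}\lesssim p_r$.

**(P2)** If the $f_\tau$ have spectra in disjoint intervals, each containing at least $1/r$ integers, then $m_r(\sum f_\tau)\lesssim\sum m_rf_\tau$.

Take $k\ge0$ of mean one, with spectrum in $[-1/r,1/r]$ and $k\lesssim r^{-1}(1+|z|/r)^{-10}$. Then $\chi=k*\sqrt{p_r}\approx\sqrt{p_r}$. The functions $\chi(z_0-\cdot)f_\tau$ have boundedly overlapping spectra, so Plancherel gives the claim.

**(P3)** If $f$ is a $K$-wave and $r\ge1/K$, then
$$r|\partial_zm_rf|+(r/K)|\partial_tm_rf|\lesssim m_rf.$$

This follows from $|p_r'|\lesssim p_r/r$, the identity $\partial_t|f|^2=-2\partial_z\operatorname{Im}\langle\partial_zf,f\rangle$, and (P1).

For $w=(t_0,z_0)$ and $1/K\le r\le1$, define the *box of radius $r$*
$$Q(w,r)=\{|t-t_0|\le r/K,\ |z-z_0|\le r\}.$$
Its concentric dilates $RQ$ are taken in $\mathbb R^2$.

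**(P4)** If $f$ is a $K$-wave, $m_rf(w)\lesssim1$ and $Q=Q(w,r)$, then
$$\sup_Q|f|^2\lesssim Kr,\qquad \operatorname{avg}_{RQ}\big(|f|^2+K^{-2}|\partial_zf|^2\big)\lesssim R\quad(R\ge1).$$

On $Q$ we have $|f|^2\lesssim m_{1/K}f\lesssim Kr\,m_rf\lesssim Kr$. If $Rr\le1$, then $m_{Rr}f\lesssim R$ on $RQ$ by (P3), and (P1) handles the derivative. If $Rr>1$, use that the total mass is $O(1/r)$.

### A stopping-time lemma

**Lemma 3.** *Let $u$ be a $K$-wave with $N\geq1$ nonzero coefficients and $\sum|c_n|^2\le1$. Let $\varepsilon\le1$ be dyadic, and put $\lambda=(|I|+K^{-1})\log2N$. For each dyadic $\alpha\ge1$ there is a family $\mathcal Q_\alpha$ of boxes, with radii $r(Q)\in[1/K,1)$, such that:*

1. *$\mathcal Q_\alpha$ covers $\{|u|>C_0\alpha\}\cap(I\times\mathbb T)$, where $C_0$ is absolute.*
2. *For each $Q=Q(w,r)\in\mathcal Q_\alpha$, the frequencies split into two sets, giving $u=u^\flat+u^\sharp$ with $\sup_Q|u^\flat|\lesssim\alpha$ and $m_ru^\sharp(w)\lesssim1$.*
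3. *For $\rho\in\{\varepsilon,1\}$,*
$$\sum_\alpha\alpha^2\sum_{Q\in\mathcal Q_\alpha,\ r(Q)<\rho}|Q|\lesssim\lambda+\rho.$$

*Proof.* Since $|u|\le\sqrt N$, we take $\mathcal Q_\alpha=\emptyset$ for $\alpha>\sqrt N$. Put $\mu_n=|c_n|^2$ and regard $\mu$ as a measure on $\mathbb Z$.

*The partition.* Partition $[-K,K]\cap\mathbb Z$ into intervals $\tau$ from left to right. Make each interval as long as possible, subject to being a singleton or having $\mu(\tau)\le\alpha^{-2}$. Two consecutive intervals have total mass greater than $\alpha^{-2}$, so there are at most $3\alpha^2$ intervals.

Let $u_\tau$ be the part of $u$ with frequencies in $\tau$, and set
$$g=\sum_\tau|u_\tau|^2,\qquad G_r=p_r*g.$$
Then $|u|^2\le3\alpha^2g$ and $G_1<2.2$.

*The boxes.* Let $\theta(r)=3$ for $r\ge\varepsilon$ and $\theta(r)=4$ for $r<\varepsilon$. Suppose $w\in I\times\mathbb T$ and $|u(w)|>C_0\alpha$. For large $C_0$, (P1) gives $G_{1/K}(w)>4$. Let $r=r_w$ be the largest dyadic number in $[1/K,1]$ with $G_r(w)>\theta(r)$. Then $r<1$ and $G_r(w)\lesssim G_{2r}(w)\le4$.

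Let $u^\flat$ be the sum of the $u_\tau$ with $\#\tau\le1/r$, and let $u^\sharp$ be the rest. By Cauchy–Schwarz, (P1) and (P3),
$$\sup_{Q(w,r)}|u^\flat|^2\lesssim\alpha^2G_r(w)\lesssim\alpha^2.$$
By (P2), $m_ru^\sharp(w)\lesssim1$. This proves property 2.

By (P3), there is an absolute $\kappa\le1/5$ such that each $G_{r'}$ with $r'\ge r$ varies by a factor at most $1.01$ on $Q(w,\kappa r)$. Vitali's lemma gives disjoint boxes $Q(w,\kappa r_w)$ whose enlargements $Q(w,r_w)$ cover the level set. These enlargements form $\mathcal Q_\alpha$, which proves property 1.

*Their measure.* If $r<\rho$ and $\rho\in\{\varepsilon,1\}$, then $G_r-G_\rho>1/2$ on $Q(w,\kappa r)$. For $\rho=\varepsilon$, this follows from $G_r(w)>4$ and $G_\varepsilon(w)\le3$. For $\rho=1$, it follows from $G_r(w)>3$ and $G_1<2.2$.

Let $I^*$ be the $1/K$-neighbourhood of $I$. Then
$$\sum_{r(Q)<\rho}|Q|\lesssim\int_{I^*}\!\int\sup_{r\le\rho}|G_r-G_\rho|^2\lesssim\sum_{k>0}\min(1,\rho k)^2\int_{I^*}|\hat g(t,k)|^2dt.$$
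The last step is the $L^2$ Poisson maximal inequality. For the frequencies $|k|\le1/\rho$, first write $G_r-G_\rho=\int_r^\rho p_s*|D_z|g\,ds$.

Write $n\sim n'$ if $n$ and $n'$ lie in the same $\tau$. Then
$$\hat g(t,k)=\sum_{n:\ n\sim n+k}\langle c_{n+k},c_n\rangle e^{-it(2nk+k^2)}.$$
The time frequencies are $2k$-separated, so
$$\int_{I^*}|\hat g(t,k)|^2dt\lesssim(|I^*|+k^{-1})\sum_{n\sim n+k}\mu_n\mu_{n+k}.$$

Multiply by $\alpha^2$ and sum. Since $\sum_{n<n',\,n\sim n'}\mu_n\mu_{n'}\le\alpha^{-2}$, the terms containing $|I^*|$ contribute $O(\lambda)$.

For the other terms, note that $n<n'$ and $n\sim n'$ force $\alpha^2\le1/\mu[n,n']$. Their contribution is therefore at most a constant times
$$\sum_{d\ge1\text{ dyadic}}\frac{\min(1,\rho d)^2}{d}\,B_d,\qquad B_d=\sum_{d\le n'-n<2d}\frac{\mu_n\mu_{n'}}{\mu[n,n']},$$
where terms with $\mu_n\mu_{n'}=0$ are omitted.

Each pair in $B_d$ satisfies $n<b\le n'$ for some $b\in d\mathbb Z$, and then
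$$\frac{\mu_n\mu_{n'}}{\mu[n,n']}\le\frac{\mu_n}{\sqrt{\mu[n,b)}}\cdot\frac{\mu_{n'}}{\sqrt{\mu[b,n']}}.$$
For fixed $b$, comparison with $\int x^{-1/2}dx$ bounds the sum over these pairs by $4\mu(b-2d,b+2d)$. Hence $B_d\lesssim1$, and the sum over $d$ is $O(\rho)$. ∎

### Proof of Theorem 2

Fix $I$ and $N$, and put $B=(1+|I|\log2N)^{1/6}$. Let $A<\infty$ be the best constant in $\|u\|_{L^6(I\times\mathbb T)}\le A\|c\|_{\ell^2}$ for scalar sums with at most $N$ terms.

*Separated waves.* Let $f_1,f_2$ be scalar $K$-waves whose spectra are at distance at least $K/2$. We first show that, for $Q=Q(w,r)$,
$$m_rf_1(w)+m_rf_2(w)\lesssim1\quad\Longrightarrow\quad\int_Q|f_1f_2|^2\lesssim|Q|.\tag{3}$$

Take a Schwartz function of modulus at least $1$ on $[-1,1]^2$, with Fourier support in $[-\frac1{10},\frac1{10}]^2$. Rescale it to $Q$ and multiply by $f_j$, obtaining $h_j$. By (P4), $\|h_j\|_{L^2(\mathbb R^2)}^2\lesssim|Q|$.

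The Fourier supports of the $h_j$ lie in $\{|\omega+\xi^2|\lesssim K/r\}$, and their $\xi$-projections are $K/4$-separated. For fixed $\xi_1+\xi_2$, the derivative of $\xi_1^2+\xi_2^2$ in $\xi_1$ thus has size $\gtrsim K$. So the integral defining $\hat h_1*\hat h_2$ runs over a set of measure $O((K/r)(1/r))=O(|Q|^{-1})$. Cauchy–Schwarz and Plancherel give (3).

Now suppose $f_1,f_2$ have at most $N$ terms altogether, and that both coefficient sequences have $\ell^2$ norm $1/2$. Apply Lemma 3, with $\varepsilon=1$, to the $\mathbb C^2$-valued wave $(f_1,f_2)$. It has at most $2K+1$ terms, so $\lambda\lesssim B^6$. Properties 1 and 2, together with (3) applied to $f_1^\sharp,f_2^\sharp$, give
$$\big|\{\min(|f_1|,|f_2|)>C\alpha\}\cap(I\times\mathbb T)\big|\lesssim\alpha^{-4}\sum_{Q\in\mathcal Q_\alpha}|Q|.$$
Property 3 then yields $\|\min(|f_1|,|f_2|)\|_6\lesssim B$. The maximum has $L^6$ norm $O(A)$. By Hölder and homogeneity,
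$$\|f_1f_2\|_{L^3(I\times\mathbb T)}\lesssim AB\|f_1(0)\|_2\|f_2(0)\|_2.\tag{4}$$

*General waves.* Let $\|c\|_{\ell^2}=1$. After a Galilean transformation, $0$ is a median of the measure $|c_n|^2$. Thus $u=f_-+c_0+f_+$, where the negative and positive frequency parts each have mass at most $1/2$.

Let $f_{\pm,k}$ be the part of $f_\pm$ with $2^k\le|n|<2^{k+1}$. Then
$$\overline{f_-}f_+=\sum_k\big(\overline{f_{-,\le k}}\,f_{+,k}+\overline{f_{-,k}}\,f_{+,<k}\big).$$
Estimate (4) applies to each product, with $K=2^{k+1}$. The $k$th summand has spectrum in $[2^k,2^{k+2}]$. The Littlewood–Paley and Minkowski inequalities bound the $L^3$ norm of the sum by the $\ell^2$ sum of the $L^3$ norms. Hence $\|f_-f_+\|_3\lesssim AB$.

Finally,
$$|u|\le1+\max(|f_-|,|f_+|)+|f_-f_+|^{1/2}.$$
Therefore $A\le C+(2\cdot2^{-3})^{1/6}A+C\sqrt{AB}$, which gives $A\lesssim B$. ∎

By the Marcinkiewicz–Zygmund theorem, Theorem 2 also holds for Hilbert-valued coefficients.

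## 3. Linear estimates on $\mathbb T\times\Sigma$

Write
$$a[u](t,z)=\|u(t,z,\cdot)\|_{L^\infty(\Sigma)},\qquad b[u](t,z)=\|u(t,z,\cdot)\|_{L^2(\Sigma)}.$$
Let $S=L^6_{t,z}L^2_y$ and $S'=L^{6/5}_{t,z}L^2_y$, and define
$$\|u\|_W=\|u\|_Z+\|u\|_S+\|\nabla u\|_S,\qquad\|f\|_Y=\|f\|_{S'}+\|\nabla f\|_{S'}.$$
Hölder's inequality gives
$$\|F(u)\|_Y\lesssim\|u\|_Z^4\|u\|_W,\qquad \|F(u)-F(v)\|_Y\lesssim(\|u\|_W+\|v\|_W)^4\|u-v\|_W.\tag{5}$$

Since $e^{it\Delta_\Sigma}$ is unitary on $L^2(\Sigma)$, Theorem 2 implies
$$\|e^{it\Delta}f\|_{S(I)}\lesssim(1+|I|\log2N)^{1/6}\|f\|_2\tag{6}$$
whenever $f$ has at most $N$ frequencies in $z$.

We say that $u$ has *frequency at most $K$* if its spectra for $|D_z|$ and $\sqrt{-\Delta_\Sigma}$ lie in $[0,K]$. In that case $a[u]\lesssim Kb[u]$ by (Q1).

**Lemma 4.** *Let $u$ be a free solution of frequency at most $K$, and let $Q$ be a box of radius $r\in[1/K,1]$. Then*
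$$\big(\operatorname{avg}_Qa[u]^{10/3}\big)^{3/10}\lesssim K(Kr)^{-1/10}D,\qquad D^2=\operatorname{avg}_{2Q}\big(b[u]^2+K^{-2}b[\partial_zu]^2\big).$$

*Proof.* Lift $u$ to $\mathbb R\times\Sigma$ and put $v=\chi(t,z)u$, where $\chi$ is a bump function on $2Q$ equal to $1$ on $Q$. On $2Q$,
$$|(i\partial_t+\Delta)v|\lesssim(K|u|+|\partial_zu|)/r.$$
Hence $\|(i\partial_t+\Delta)v\|_{L^1L^2}\lesssim r^{1/2}D$.

By (Q1) and the explicit kernel on $\mathbb R$, the propagator on $\mathbb R\times\Sigma$, smoothly localized to $\Sigma$-frequencies $O(K)$, has kernel $O(|t|^{-3/2})$ for $|t|\le c/K$. The function $v$ is supported in a time interval of length $O(1/K)$. The Strichartz estimate therefore gives $\|v\|_{L^{10/3}_{t,z,y}}\lesssim r^{1/2}D$.

Bernstein's inequality on $\Sigma$ costs $K^{3/5}$, and $|Q|\approx r^2/K$. The claim follows. ∎

**Proposition 5.** *If $u=e^{it\Delta}f$ has frequency at most $N$ and $|I|\log2N\lesssim1$, then*
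$$\|u\|_{Z(I)}^6\lesssim\|f\|_{H^1}^2\sup_K\|P_Ku\|_{Z(I)}^4\lesssim\|f\|_{H^1}^6.$$

*Proof.* Put $a_K=a[P_Ku]$ and $\gamma_K=K\|P_Kf\|_2$. By (6), $\|a_K\|_6\lesssim\gamma_K$, which gives the second inequality.

For $L\le K$, tile $I\times[0,2\pi]$ by boxes $Q$ with half-widths $(KL)^{-1}$ in $t$ and $L^{-1}$ in $z$. Their doubles enlarge $I$ by $O(1/K)$, which is harmless in (6). Lemma 4 with $r=1/L$, Hölder and (6) give
$$\sum_Q|Q|\big(\operatorname{avg}_Qa_K^3\big)^2\lesssim(L/K)^{6/10}\gamma_K^6.$$
By the fundamental theorem of calculus in $t$ and $z$,
$$\sup_Qa_L\lesssim L\sum_{i,j\in\{0,1\}}\operatorname{avg}_Q\,b\big[(KL)^{-i}L^{-j}\partial_t^i\partial_z^jP_Lu\big].$$
The functions in brackets are free solutions with $L^2$ norm $O(\|P_Lf\|_2)$. So (6) gives $\sum_Q|Q|\sup_Qa_L^6\lesssim\gamma_L^6$. By Cauchy–Schwarz in $Q$,
$$\|a_Ka_L\|_3\lesssim(L/K)^{1/10}\gamma_K\gamma_L.$$

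Expand $(\sum_Ka_K)^6$, and in each term pair the highest frequency with the lowest. This gives
$$\|u\|_Z^6\lesssim\sup_K\|a_K\|_6^4\sum_{L\le K}\big(1+\log(K/L)\big)^4(L/K)^{1/10}\gamma_K\gamma_L.$$
Schur's test completes the proof. ∎

The next lemma shows that, on intervals much shorter than $1/\log K$, the $Z$ norm comes from values near the largest possible size.

**Lemma 6.** *Let $u$ be a free solution of frequency at most $K$, with $\|u(0)\|_2\le1/K$. For $0<\delta\le1$,*
$$\big\|\min(a[u],\delta K^{1/2})\big\|_{L^6(I\times\mathbb T)}^6\lesssim(|I|+K^{-1})\log2K+\delta^{1/2}.$$

*Proof.* Apply Lemma 3 to the $L^2(\Sigma)$-valued $K$-wave $Ke^{-it\Delta_\Sigma}u$, with $\varepsilon\approx\delta^{1/2}$. Outside the boxes of $\mathcal Q_\alpha$ we have $a[u]\lesssim\alpha$.

On a box $Q$ of radius $r$, the corresponding splitting of $u$ satisfies
$$\sup_Qa[u^\flat]\lesssim\alpha,\qquad\sup_Qa[u^\sharp]^2\lesssim Kr,\qquad\operatorname{avg}_Qa[u^\sharp]^{10/3}\lesssim(Kr)^{-1/3},$$
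by (P4) and Lemma 4. Thus $Q\cap\{a[u]>C\alpha\}$ is empty unless $\alpha^2\lesssim Kr$, and in all cases
$$|Q\cap\{a[u]>C\alpha\}|\lesssim\alpha^{-4}\min\big(1,\alpha^2/(Kr)\big)^{1/3}|Q|.$$

Multiply by $\alpha^6$, and sum over $Q$ and over $\alpha\le\delta K^{1/2}$. By property 3, the boxes with $r<\varepsilon$ contribute $O(\lambda+\varepsilon)$. The others contribute $O((1+\lambda)(\delta^2/\varepsilon)^{1/3})$. The region $a[u]\lesssim1$ contributes $O(|I|)$. ∎

**Corollary 7.** *Let $u\in C(I;H^2)$ solve $(i\partial_t+\Delta)u=f_1+f_2$, and let $t_0\in I$. Then*
$$\|u\|_{L^\infty H^1}+\|u\|_W\lesssim\|u(t_0)\|_{H^1}+\|f_1\|_Y+\|f_2\|_{L^1H^1}+e^{-1/|I|}\|u\|_{L^\infty H^2}.\tag{7}$$

*Proof.* Take $N\approx e^{2/|I|}$. For $P_{\le N}u$, use Proposition 5, estimate (6) and its dual, and the Christ–Kiselev lemma. Derivatives are handled by noting that $\partial_z$ and $\sqrt{-\Delta_\Sigma}$ commute with the flow, and that $b[\nabla_yu]=b[\sqrt{-\Delta_\Sigma}\,u]$.

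For $(1-P_{\le N})u$, Bernstein's inequality bounds the left side by $CN^{-1/2}\|u\|_{L^\infty H^2}$. ∎

## 4. Solutions in $H^2$

Write $\|V\|_*=\|V\|_{L^{3/2}_{t,z}L^\infty_y}$.

**Lemma 8.** *Let $\sigma>0$, and let $N\ge N_0(\sigma)$ be dyadic. Suppose that $V=(V_1,V_2)$ satisfies*
$$\|(1-\varphi(D_z/M))V\|_*\le M^{-\sigma}\quad\text{for all dyadic }M\ge N.\tag{8}$$
*If $w\in C(I;H^2)$ solves $(i\partial_t+\Delta)w=V_1w+V_2\bar w$, then for $t_0\in I$,*
$$\|w\|_{L^\infty L^2}\le\exp\big(C(1+|I|\log N+\|V\|_*^{3/2})\big)\|w(t_0)\|_2.$$

*Proof.* By subdivision, we may assume that $|I|\log N\le1$ and $\|V\|_*\le\eta$ for a small constant $\eta$.

For $M\ge N$, let $\Pi_j$ project onto the $z$-frequencies in $[jM,(j+1)M)$. Define
$$\|w\|_M=\|\Pi_jw\|_{L^6_t\ell^2_jL^6_zL^2_y},\qquad\|f\|_M'=\|\Pi_jf\|_{L^{6/5}_t\ell^2_jL^{6/5}_zL^2_y},\qquad\Lambda_M=\frac{\log M}{\log N}.$$
By (6) and Minkowski, $\|e^{it\Delta}f\|_M\lesssim\Lambda_M\|f\|_2$.

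Decompose $V=\sum_{M\ge N}V^M$ smoothly in the $z$-frequency, with $V^N=\varphi(D_z/N)V$. Then $V^M$ has $z$-frequencies at most $M$. Also $\|V^N\|_*\lesssim\eta$, and $\|V^M\|_*\lesssim_\sigma M^{-\sigma}$ for $M>N$.

Multiplication by $V^M$ couples each frequency block to $O(1)$ blocks. The $\Pi_j$ are uniformly bounded on $L^{6/5}_zL^2_y$ by the M. Riesz theorem. Therefore
$$\|V_1^Mw+V_2^M\bar w\|_M'\lesssim\|V^M\|_*\|w\|_M.$$

The quantity $x=\|w\|_{L^\infty L^2}+\sup_M\Lambda_M^{-1}\|w\|_M$ is finite by Sobolev embedding. Duality and the Christ–Kiselev lemma give
$$x\lesssim\|w(t_0)\|_2+\sum_{M\ge N}\Lambda_M^2\|V^M\|_*\,x\lesssim\|w(t_0)\|_2+(\eta+C_\sigma N^{-\sigma})x.$$
The last term can be absorbed. ∎

Since $H^2(X)$ is an algebra, (1) is locally well-posed in $H^2$, and a solution continues as long as its $H^2$ norm stays bounded. Such solutions conserve mass and $\mathcal E$. If $\mathcal E(u)\le E$, then
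$$\|u\|_{H^2}\approx_E\|\partial_tu\|_2+\|u\|_2.\tag{9}$$
This follows from $\operatorname{Re}\langle-\Delta u,F(u)\rangle\ge0$ and $\|F(u)\|_2\lesssim\|u\|_{H^1}^4\|u\|_{H^2}$.

Let $u,v$ be solutions on $I$ with $H^2$ norms at most $N\ge2$. Their difference solves the equation in Lemma 8, with $V=V(u,v)$ a homogeneous quartic polynomial in $u,v,\bar u,\bar v$. We have $\|V\|_*\lesssim\|u\|_Z^4+\|v\|_Z^4$ and
$$\|(1-\varphi(D_z/M))V\|_\infty\lesssim M^{-1/2}N^4.\tag{10}$$
Thus (8) holds with $\sigma=1/4$ for $M\geq CN^{16}$, and
$$\|u-v\|_{L^\infty L^2}\le\exp\big(C(1+|I|\log N+\|u\|_Z^6+\|v\|_Z^6)\big)\|u(t_0)-v(t_0)\|_2.\tag{11}$$
Take $v=u(\cdot+h)$, divide by $h$, and let $h\to0$. By (9),
$$\|u\|_{L^\infty H^2}\le C_E\exp\big(C(|I|\log N+\|u\|_Z^6)\big)\|u(t_0)\|_{H^2}.\tag{12}$$

## 5. The large data bound

**Proposition 9.** *For every $E$ there are $c_E,C_E>0$ with the following property. If $u\in C(I;H^2)$ solves (1), $\mathcal E(u)\le E$, and $|I|\log(2+\|u\|_{L^\infty H^2})\le c_E$, then $\|u\|_{Z(I)}\le C_E$.*

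*Proof.* Call $E$ *good* if the statement holds. By (5), (7) and continuity, small $E$ are good.

Call a sequence $w_n\in C(I_n;H^2)$ *tame* if
$$|I_n|\log(2+\|w_n\|_{L^\infty H^2})\to0.$$
For tame sequences, the last term in (7) is $o(1)$, uniformly over subintervals. In particular, tame solutions with bounded energy and bounded $Z$ norm have bounded $W$ norm. To see this, split into intervals with small $Z$ norm and use (5) and (7).

Suppose that the supremum $E_*$ of the good values is finite. Then there is a tame sequence of solutions with
$$\limsup\mathcal E(u_n)\le E_*,\qquad\|u_n\|_{Z(I_n)}\to\infty.$$
We pass to subsequences freely, and allow constants to depend on $E_*$.

**Step 1: concentration.** Fix a small $\eta>0$ and choose $J_n\subset I_n$ with $\|u_n\|_{Z(J_n)}=\eta$. Let $\ell_n$ be the free solution that agrees with $u_n$ at an endpoint of $J_n$. By (5) and (7), for large $n$,
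$$\|u_n-\ell_n\|_{Z(J_n)}\lesssim\eta^4.$$

Apply Proposition 5 to $\ell_n$, truncated as in the proof of Corollary 7. It gives $K_n$ with $\|P_{K_n}\ell_n\|_{Z(J_n)}\gtrsim\eta^{3/2}$. The operators $P_K$ are uniformly bounded on $Z$, so
$$\|P_{K_n}u_n\|_{Z(J_n)}\gtrsim\eta^{3/2}.\tag{13}$$
By Bernstein, the left side is at most $C|I_n|^{1/6}K_n^{1/2}$, and also at most $CK_n^{-1/2}\|u_n\|_{L^\infty H^2}$. Hence
$$K_n\to\infty,\qquad|I_n|\log K_n\to0.\tag{14}$$

If $|P_{K_n}u_n|\le\delta K_n^{1/2}$ on $J_n\times X$, then Lemma 6 bounds the left side of (13) by $C(\delta^{1/12}+\eta^4)+o(1)$. This is impossible for a small fixed $\delta$. After translating time, we therefore have $0\in I_n$ and points $x_n=(z_n,y_n)$ with
$$|P_{K_n}u_n(0,x_n)|\ge\delta K_n^{1/2}.\tag{15}$$

**Step 2: removing a profile.** Put $h=1/K_n$. For a function $w$ on $I_n\times X$, define
$$\tilde w(s,\xi)=h^{1/2}w\big(h^2s,\ z_n+h\xi_1,\ \exp_{y_n}(h\xi')\big),\qquad\xi=(\xi_1,\xi')\in\mathbb R\times\mathbb R^2,\quad|\xi|<c/h.$$
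Let $\mathcal T_n$ be the inverse operation on compactly supported functions. The rescaled metrics $g_n$ converge smoothly to the Euclidean metric on compact sets.

This scaling preserves the equation and the norms $\|\nabla w\|_2$, $\|w\|_6$, $\|w\|_Z$ and $\|\nabla w\|_S$. For a forcing term $f$, scaled like $F(w)$, it preserves $\|\nabla f\|_{S'}$ and $\|\nabla f\|_{L^1L^2}$. The undifferentiated parts of the $H^1$, $W$ and $Y$ norms other than $Z$ gain a factor $h$.

The functions $\tilde u_n(0)$ converge to some $\phi\in\dot H^1(\mathbb R^3)$, weakly in $H^1_{\rm loc}$ and strongly in $L^5_{\rm loc}$. By (15), (Q1) and the $L^6$ bound,
$$\delta\lesssim\int_{|\xi|\le R}|\tilde u_n(0)|+R^{-1}.$$
Thus $\phi\ne0$.

Let $E_0(\phi)=\frac12\|\nabla\phi\|_2^2+\frac16\|\phi\|_6^6$. For $\phi^0\in C_c^\infty(\mathbb R^3)$, expanding the powers and using the convergence above gives
$$\mathcal E(u_n(0)-\mathcal T_n\phi^0)-\mathcal E(u_n(0))\to E_0(\phi-\phi^0)-E_0(\phi).$$
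Choose test functions $\phi_n\to\phi$ in $\dot H^1$ sufficiently slowly, and set $r_n=u_n(0)-\mathcal T_n\phi_n$. We can arrange that $\phi_n$ is supported in $|\xi|\le K_n^{1/2}$, that $\|\mathcal T_n\phi_n\|_{H^2}\le K_n^2$, and that
$$\limsup\mathcal E(r_n)\le E_*-E_0(\phi),\qquad\tilde r_n\to0\text{ in }L^2_{\rm loc}.$$

Let $v_n$ solve (1) with data $r_n$. For large $n$, its energy lies below a fixed good value $E'$. As long as $2+\|v_n\|_{H^2}\le e^{c_{E'}/|I_n|}$ within $I_n$, its $Z$ norm is at most $C_{E'}$. Estimate (12) then gives the stronger bound
$$\|v_n\|_{H^2}\lesssim\|r_n\|_{H^2}\le e^{o(1)/|I_n|}.$$
By continuity, $v_n$ exists on all of $I_n$, is tame, and is bounded in $W(I_n)$.

**Step 3: the remainder vanishes near the profile.** We claim that, for every $T$,
$$\int_{h^{-2}I_n\cap[-T,T]}\int_{|\xi|\le T}\big(|\tilde v_n|^2+|\nabla\tilde v_n|^2\big)\to0.\tag{16}$$

Let $\chi_R(\xi)=\varphi(|\xi|/2R)$. The local mass identity for the metric $g_n$ gives
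$$\|\chi_R\tilde v_n(s)\|_2\le\|\chi_R\tilde r_n\|_2+C|s|/R.$$
Letting $n\to\infty$ and then $R\to\infty$ shows that $\tilde v_n(s)\to0$ in $L^2_{\rm loc}$, uniformly for bounded $s$.

Next use the Morawetz identity for $g_n$, with weight $m=\chi_R\langle\xi\rangle$ and $v=\tilde v_n$:
$$\frac d{ds}\,2\operatorname{Im}\int\bar v\,\nabla m\cdot\nabla v=\int4\operatorname{Hess}m(\nabla v,\nabla\bar v)-(\Delta^2m)|v|^2+\tfrac43(\Delta m)|v|^6.$$
For fixed $R$, the time-boundary terms and the $\Delta^2m$ term tend to zero by the local $L^2$ convergence.

Up to uniform $o(1)$ errors, $\operatorname{Hess}m\ge\langle\xi\rangle^{-3}$ on $|\xi|\le R$, and $\operatorname{Hess}m=O(1/R)$ elsewhere. By the energy bound, the upper limit of the gradient term in (16) is $O_T(1/R)$. This proves (16).

**Step 4: evolving the profile.** On $\mathbb R_s\times\mathbb R_{\xi_1}\times\mathbb R^2_{\xi'}$, put $\|w\|_{\dot W}=\|w\|_Z+\|\nabla w\|_S$. We have
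$$\|w\|_{\dot W}\lesssim\|\nabla w(0)\|_2+\|\nabla(i\partial_s+\Delta)w\|_{S'+L^1L^2}.\tag{17}$$
For free solutions, the $S$ bound is the one-dimensional Strichartz estimate. The $Z$ bound follows from the endpoint Strichartz estimate and
$$\|w\|_Z^6\lesssim\|w\|_{L^\infty L^6}^4\|\nabla w\|_{L^2L^6}^2,$$
which is the Gagliardo–Nirenberg inequality in $\xi'$. Duality and the Christ–Kiselev lemma then give (17).

Let $U$ be the solution from (Q3) with data $\phi$. Since $\|U\|_\infty^2\lesssim\|U\|_6\|\nabla U\|_6$, we have $F(U)\in L^1\dot H^1$. The closure of $C_c^\infty(\mathbb R^4)$ in $\dot W$ contains free solutions with Schwartz data and is stable under sharp time cutoffs. By density and Duhamel's formula, it contains $U$.

Given $0<\varepsilon<1$, choose $\psi\in C_c^\infty(\mathbb R^4)$ and $\phi^0\in C_c^\infty(\mathbb R^3)$ with
$$\|U-\psi\|_{\dot W}+\|\phi-\phi^0\|_{\dot H^1}\le\varepsilon.$$
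Define $U^0$ on $\mathbb R^3$ and $U_n$ on $X$ by the linear problems
$$(i\partial_s+\Delta)U^0=F(\psi),\qquad U^0(0)=\phi^0,$$
$$(i\partial_t+\Delta)U_n=F(\mathcal T_n\psi),\qquad U_n(0)=\mathcal T_n\phi^0.$$
By (17) and Hölder, $\|U^0-\psi\|_{\dot W}\lesssim\varepsilon$. Also $\|U_n\|_{L^\infty H^2}\le C_\varepsilon K_n$, so $U_n$ is tame. We claim that
$$\limsup_n\|U_n-\mathcal T_n\psi\|_{W(I_n)}\lesssim\varepsilon,\tag{18}$$
with a constant independent of $\varepsilon$. Take $T$ so large that $\psi=0$ for $|s|\ge T/2$.

*Times $|t|\le Th^2$.* For large $R$, the function $\chi_RU^0$ has data $\phi^0$ and satisfies
$$(i\partial_s+\Delta_{g_n})(\chi_RU^0)=F(\psi)+[\Delta,\chi_R]U^0+(\Delta_{g_n}-\Delta)(\chi_RU^0).$$
The function $U^0(s)$ is Schwartz, uniformly for $|s|\le T$. So the last two terms tend to zero in $L^1([-T,T];H^1)$ as $n\to\infty$ and then $R\to\infty$. Applying (7) to $U_n-\mathcal T_n(\chi_RU^0)$ proves (18) on this part of $I_n$, with a constant independent of $T$.

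*Times $|t|\ge Th^2$.* By Duhamel's formula, it suffices to show that
$$\lim_{T\to\infty}\limsup_n\|e^{it\Delta}\mathcal T_n\zeta\|_{W(D_n)}=0,\qquad D_n=\{Th^2/2\le|t|\le2|I_n|\},\tag{19}$$
uniformly for $\zeta$ in a bounded family of test functions with common compact support.

Let $M=RK_n$ with $R$ dyadic. The part $(1-P_{\le M})\mathcal T_n\zeta$ has $H^1$ norm $O(1/R)$, so it contributes $O(1/R)+o(1)$ by (7).

For $w=e^{it\Delta}P_{\le M}\mathcal T_n\zeta$, Bernstein gives $\|w\|_W\lesssim M\|w\|_S$. Moreover $\|\mathcal T_n\zeta\|_2\lesssim h$ and $\|\mathcal T_n\zeta\|_{L^1_zL^2_y}\lesssim h^{3/2}$. Therefore
$$\|w\|_{W(D_n)}^6\lesssim M^6\int_{D_n}\|w\|_2^2\,\|w\|_{L^\infty_zL^2_y}^4dt\lesssim M^6h^8\int_{D_n}\|k_M(t)\|_\infty^4dt.$$

Apply Dirichlet's approximation theorem and (Q2). The fraction $0/1$ contributes $O(M^2/T)$ to the last integral. Each other fraction $j/q$ contributes $O(M^2/q^2)$, and for each $q$ only $O(q|I_n|)$ nonzero numerators occur. Thus
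$$\|w\|_{W(D_n)}^6\lesssim R^8\big(T^{-1}+|I_n|\log M\big).$$
Let $n\to\infty$, using (14), then $T\to\infty$, and then $R\to\infty$. This proves (19), and hence (18).

**Step 5: the contradiction.** Put $A_n=v_n+U_n$. The upper limit of $\|A_n\|_W$ is bounded independently of $\varepsilon$, and $\limsup\|u_n(0)-A_n(0)\|_{H^1}\lesssim\varepsilon$. We have
$$F(A_n)-(i\partial_t+\Delta)A_n=\big[F(v_n+U_n)-F(v_n+\mathcal T_n\psi)\big]+e_n,$$
where $e_n=F(v_n+\mathcal T_n\psi)-F(v_n)-F(\mathcal T_n\psi)$.

By (5) and (18), the bracket is $O(\varepsilon)$ in $Y$ for large $n$. In the rescaled variables, $e_n$ and its gradient are bounded by
$$C_\psi(1+|\tilde v_n|^3)\cdot\mathbf 1_{\operatorname{supp}\psi}\big(|\tilde v_n|+|\nabla\tilde v_n|\big).$$
On $\operatorname{supp}\psi$, the first factor is bounded in $L^2_{s,\xi_1}L^\infty_{\xi'}$. The second is bounded in $L^6_{s,\xi_1}L^2_{\xi'}$ and tends to zero in $L^2$ by (16). It therefore tends to zero in $L^3_{s,\xi_1}L^2_{\xi'}$. By Hölder, $\|e_n\|_Y\to0$.

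Split $I_n$ into intervals $J$ on which $\|A_n\|_{W(J)}\le\eta_0$, where $\eta_0$ is a small constant. Their number is bounded independently of $n$ and $\varepsilon$, for large $n$. The sequence $w_n=u_n-A_n$ is tame, so (5) and (7) give, for $t_J\in J$,
$$\|w_n\|_{L^\infty(J)H^1}+\|w_n\|_{W(J)}\lesssim\|w_n(t_J)\|_{H^1}+\varepsilon+\big(\eta_0+\|w_n\|_{W(J)}\big)^4\|w_n\|_{W(J)}.$$
The same holds on subintervals of $J$. For sufficiently small $\varepsilon$, continuity and iteration from $t=0$ yield $\|w_n\|_{W(I_n)}\lesssim\varepsilon$. Hence $\|u_n\|_{Z(I_n)}$ is bounded, a contradiction. ∎

## 6. Proof of Theorem 1

**Data in $H^s$, $s\ge2$.** Let $u$ be an $H^2$ solution on $I$ with $\mathcal E(u)\le E$, and put $N=2+\|u\|_{L^\infty(I)H^2}$. Proposition 9 and subdivision give
$$\|u\|_{Z(J)}^6\le C_E(1+|J|\log N)\qquad(J\subset I).\tag{20}$$
By (12), $N\le C_EN^{C_E|I|}(2+\|u(t_0)\|_{H^2})$. So there is $T_E>0$ such that
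$$N\le C_E(2+\|u(t_0)\|_{H^2})^2\qquad\text{if }|I|\le T_E.\tag{21}$$

Since $T_E$ depends only on $E$, all $H^2$ solutions are global. They are locally bounded, so they satisfy (2). The estimate $\|F(u)\|_{H^s}\lesssim\|u\|_\infty^4\|u\|_{H^s}$ and Gronwall's inequality give persistence of $H^s$ regularity for $s\ge2$.

**Existence in $H^1$.** Let $u^K$ be the solution with data $P_{\le K}u_0$. Constants may now depend on $\|u_0\|_{H^1}$. For small $T$, (21) gives $\|u^K\|_{L^\infty([-T,T])H^2}\lesssim K^2$. By (11) and (20), after decreasing $T$,
$$\|u^{2K}-u^K\|_{L^\infty([-T,T])L^2}\lesssim K^{CT}K^{-1}\le K^{-1/2}.$$
Thus $u^K$ converges in $C_tL^2$ to some $u\in L^\infty_tH^1$. By interpolation it also converges in $C_tL^5$, so $u$ solves (1).

Take $K=N^3$. Bernstein and (20) give
$$\|P_{\le N}u\|_{Z(J)}\lesssim\|u^K\|_{Z(J)}+N^{3/2}K^{-1/2}\lesssim(1+|J|\log N)^{1/6}.$$
So (2) holds on $[-T,T]$, with $A$ and $T$ depending only on $\|u_0\|_{H^1}$.

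**Uniqueness.** Let $u,v\in C(I;L^2)$ be solutions that satisfy (2) and have $H^1$ norms at most $A$. Bernstein in $z$ gives $\|P_Ku\|_S\lesssim_AK^{-2/3}$. Telescoping, we obtain
$$\|F(u)-F(P_{\le N}u)\|_{S'}\lesssim_A\sum_{K\ge N}(\log K)^{2/3}K^{-2/3}\lesssim N^{-1/2},$$
and likewise for $v$.

By (2), we can split $I$ into $O_A(1+|I|\log N)$ intervals $J$ of length at most $1/\log N$, on which $P_{\le N}u$ and $P_{\le N}v$ have small $Z$ norm. Apply (6) and its inhomogeneous version to $w=P_{\le N}(u-v)$, and absorb the term $F(P_{\le N}u)-F(P_{\le N}v)$. This gives
$$\|w\|_{L^\infty(J)L^2}+\|w\|_{S(J)}\le C\|w(t_J)\|_2+C_AN^{-1/2}.$$

If $|I|$ is small in terms of $A$, iteration over these intervals loses at most $C_AN^{1/4}$. The remaining frequencies contribute $O_A(N^{-1})$. Thus
$$\|u-v\|_{L^\infty L^2}\lesssim_AN^{1/4}\|u(t_0)-v(t_0)\|_2+N^{-1/4}.$$
Optimizing in $N$ gives
$$\|u-v\|_{L^\infty(I)L^2}\lesssim_A\|u(t_0)-v(t_0)\|_2^{1/2},\tag{22}$$
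which implies uniqueness.

**Conservation and continuity.** Mass is conserved by the $L^2$ convergence. Weak lower semicontinuity gives $\mathcal E(u(t))\le\mathcal E(u_0)$. Solving backwards from $u(t)$ and using uniqueness gives the reverse inequality. Hence $\mathcal E$ is conserved, and the construction iterates to a global solution. This proves (a), apart from continuity in time.

Suppose $u_{0,n}\to u_0$ in $H^1$ and $t_n\to t$. By iterating (22), $u_n(t_n)\to u(t)$ in $L^2$, and hence weakly in $H^1$. The values of $\mathcal E$ converge as well. Both terms of $\mathcal E$ are weakly lower semicontinuous, so the $H^1$ norms converge. Therefore $u_n(t_n)\to u(t)$ strongly in $H^1$. This proves $u\in C(\mathbb R;H^1)$ and (b).

**Data in $H^s$, $1<s<2$.** By (20), (5) and (7), we can split $[-T,T]$ into $O(1+T\log K)$ intervals of length at most $1/(10\log 2K)$, on which $u^K$ and $u^{2K}$ have small $W$ norm. Applying (5) and (7) to their difference and iterating gives
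$$\|u^{2K}-u^K\|_W\lesssim K^{CT}\big(\|P_{2K}u_0\|_{H^1}+K^{-1}\big)\lesssim_{u_0}K^{-(s-1)/2}.$$
Here $T$ is chosen small depending only on $s$ and $\|u_0\|_{H^1}$. In particular, $\|u^K\|_Z$ is bounded uniformly in $K$.

Consider the potential $V(u^K,v)$, where $v$ is $u^{2K}$ or a small time translate of $u^K$. Compare it with the same potential at index $L=\min(K,L_M)$, where $L_M\approx M^{1/32}$ is dyadic. The preceding estimate and (10) give
$$\|(1-\varphi(D_z/M))V\|_*\lesssim_{u_0}M^{-(s-1)/64}+M^{-1/4}.$$
So (8) holds with parameters independent of $K$. Lemma 8 and (9) now give, on $[-T/2,T/2]$,
$$\|u^{2K}-u^K\|_{L^\infty L^2}\lesssim_{u_0}\|P_{2K}u_0\|_2,\qquad\|u^K\|_{L^\infty H^2}\lesssim_{u_0}\|P_{\le K}u_0\|_{H^2}.$$

With $d_K=u^{2K}-u^K$, the sequence $K^s\|d_K\|_{L^\infty L^2}+K^{s-2}\|d_K\|_{L^\infty H^2}$ is therefore square summable. By real interpolation, $\sum d_K$ converges in $C_tH^s$. The time step depends only on $s$ and the conserved energy, so iteration proves (c).

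**Small focusing data.** Now take $\mathcal E=\frac12\|u\|_{H^1}^2-\frac16\|u\|_6^6$. On a small $H^1$ ball, $\mathcal E\approx\|u\|_{H^1}^2$, so $H^2$ solutions with small data stay small.

Estimate (9) follows by absorbing $\|u\|_{H^1}^4\|u\|_{H^2}$. Only the small data case of Proposition 9 is needed, and its proof does not use the sign. Finally, $\mathcal E-\frac14\|\cdot\|_{H^1}^2$ is convex on a small ball, which supplies the lower semicontinuity and strong convergence used above. The rest of the proof is unchanged. ∎
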